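\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\Ib}{\overline{\mathcal I}}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\g}{\mathfrak g}
\newcommand{\dl}{d\log}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Lie}{Lie}
\begin{document}
\title{Zero entropy and integrability for cluster maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the reduced symplectic map attached to an arbitrary sequence of mutations that returns a quiver to itself. We prove that it has zero algebraic entropy if and only if it is Liouville integrable or superintegrable by rational first integrals, and that its degrees then grow at most quadratically. In particular the reduced $T$-systems of all affine $\boxtimes$ affine quivers are integrable. In dimension greater than four, one implication uses the existence of good minimal models, established in two preprints of 2026.
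\end{abstract}

\section{Introduction}
Take a quiver with $N$ vertices, no loops or $2$-cycles, and exchange matrix $B=(b_{ij})$ of rank $2m>0$. Mutation at a vertex $k$ changes the quiver and replaces the cluster variable $x_k$ by
\[
x_k'=\frac1{x_k}\Big(\prod_i x_i^{[b_{ik}]_+}+\prod_i x_i^{[-b_{ik}]_+}\Big),\qquad [b]_+=\max(b,0).
\]
If a sequence of mutations followed by a relabelling restores the quiver, it defines a birational map $\varphi$ of $\C^N$, called a cluster map. This map preserves the two-form $\omega=\sum_{i<j}b_{ij}\,\dl x_i\wedge\dl x_j$ \cite{GSV}. As in \cite{FH,Pal}, the monomials with exponents in the image of $B$ define a torus $T$ of dimension $2m$ on which $\omega$ is symplectic, and $\varphi$ induces a symplectic birational map $\hat\varphi$ of $T$. This is the reduced cluster map. Its algebraic entropy \cite{BV} is $\lim\frac1n\log\deg\hat\varphi^n$.

It has long been conjectured that Liouville--Arnold integrability corresponds to zero entropy; for cluster maps see \cite[Section 3]{FH} and \cite{IK}. Maps of surfaces are understood through \cite{Giz,DF}. In higher dimension integrability has been proved one family at a time, by constructing first integrals. Fordy and Hone \cite{FH} did this for families of period one quivers, and Goncharov and Kenyon \cite{GK} for quivers from dimer models on a torus. Pallister \cite{Pal} treated the friezes of type $\tilde E$, $\tilde D_6$, and $\tilde D_N$ with $N$ odd. Galashin and Pylyavskyy \cite{GP3} classified the bipartite recurrent quivers whose $T$-systems can have zero entropy, and conjectured integrability for them.

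We treat all cluster maps at once. A cluster map can have more than $m$ independent first integrals, so we use the form of Liouville integrability that allows for this \cite{Nek,MF}.

\begin{definition}\label{def}
The map $\hat\varphi$ is integrable if, for some $c\le m$, it has $2m-c$ algebraically independent rational first integrals whose generic common level sets are isotropic.
\end{definition}

For $c=m$ this says that there are $m$ independent rational first integrals in involution. For $c<m$ the map is superintegrable. In that case Darboux coordinates on the space of all first integrals give $m$ analytic first integrals in involution near each generic level set.

\begin{theorem}\label{main}
For every reduced cluster map $\hat\varphi$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\hat\varphi$ has zero algebraic entropy;
\item[(ii)] $\hat\varphi$ is integrable;
\item[(iii)] $\deg\hat\varphi^n=O(n^2)$.
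\end{enumerate}
When they hold, the components of a generic level set of all rational first integrals are birational to semi-abelian varieties, on which an iterate of $\hat\varphi$ acts by translations.
\end{theorem}

In particular a reduced cluster map cannot have cubic or intermediate degree growth. The theorem fails for general symplectic birational maps. For example, let $J$ be a unipotent $3\times3$ Jordan block. The monomial map of $(\C^*)^6$ with matrix $J\oplus J^{-T}$ has quadratic growth and only two independent first integrals.

The implication (i)$\Rightarrow$(ii), and the last sentence of the theorem, use the existence of good minimal models (Theorem \ref{gmm}) at one point. This is classical up to dimension three. In higher dimension we quote it from the recent preprints \cite{O1,O2}. The following statements do not depend on those preprints.

\begin{theorem}\label{uncond}
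We have \textup{(ii)}$\Rightarrow$\textup{(iii)}$\Rightarrow$\textup{(i)}. Every reduced cluster map of zero entropy has a nonconstant rational first integral. If $B$ has rank at most $4$, all of Theorem \ref{main} holds.
\end{theorem}

Theorem \ref{main} applies to the whole classification in \cite{GP3}, whose affine $\boxtimes$ affine part consists of $40$ infinite families and $13$ exceptional quivers.

\begin{corollary}\label{cor}
The reduced $T$-system map of a connected bipartite recurrent quiver with a weakly subadditive labeling is integrable.
\end{corollary}

Galashin and Pylyavskyy state their integrability conjecture for $Y$-systems. The corollary proves it, in the sense of Definition \ref{def}, on the symplectic leaf parametrized by the $T$-system. We make no claim about the other leaves.

The paper is organized as follows. Section 2 collects the properties of cluster maps that we need. Section 3 gives the main tool: a birational map of zero entropy has a first integral or a quotient that is a translation. Section 4 describes the generic level set of the first integrals and its symplectic reduction. In Section 5 we show that this reduction has no translation quotient, and deduce the results above.

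\section{Background material on cluster maps and birational geometry}
\subsection{The reduced map and its divisors}
Let $b_k$ be the $k$th column of $B$, and let $M=\Z^N\cap\sum_k\Q b_k$. For $\mu\in M$ write $y^\mu=\prod_i x_i^{\mu_i}$, and let $y_1,\dots,y_{2m}$ correspond to a basis of $M$. Put $T=\operatorname{Spec}\C[M]$, $K=\C(T)$ and $\sigma=\hat\varphi^*$. The form $\omega$ is a rational linear combination of the $\dl y_i\wedge\dl y_j$. Up to sign its Poisson bracket is
\[
\{y^\mu,y^\nu\}=\langle\mu,\nu\rangle y^{\mu+\nu},\qquad\text{where }\langle b_k,\mu\rangle=\mu_k .
\]
After a linear identification of the two lattices, which preserves $\langle\,,\rangle$, mutation at $k$ reads
\begin{equation}\label{mut}
y'^{\,\mu}=y^\mu(1+y^{b_k})^{-\langle b_k,\mu\rangle},\qquad b_k'=-b_k,\qquad b_i'=b_i+[\langle b_k,b_i\rangle]_+b_k\quad(i\ne k).
\end{equation}

We identify prime divisors on birational models with their valuations. Let $\T$ be the set of boundary divisors of toric compactifications of $T$. The form $\omega^m$ has at most a simple pole along any divisor, and it has a pole exactly along the members of $\T$. Along these, $\omega$ is nondegenerate as a logarithmic form.

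For primitive $a\in M$ let $u_a\in M^*$ be the primitive positive multiple of $\langle a,\cdot\rangle$. For $\zeta\in\C^*$ and $j\in\Z$, let $v_{a,\zeta,j}$ be the divisor $y^a=\zeta$ in the torus with coordinates
\begin{equation}\label{chart}
y^\mu(y^a-\zeta)^{-ju_a(\mu)}.
\end{equation}
Thus $v_{a,\zeta,j}(y^\mu)=ju_a(\mu)$ and $v_{a,\zeta,j}=v_{-a,1/\zeta,-j}$. If $b_k=c_ka$ with $c_k>0$, write $\langle b_k,\cdot\rangle=e_ku_a$. Let $\ell(a,\zeta)$ be the sum of the $e_k$ over all such $k$ with $\zeta^{c_k}=-1$. Define $\D$ to consist of all prime divisors of $T$, together with the finitely many $v_{a,\zeta,j}$ with $1\le j\le\ell(a,\zeta)$. This is a version of the blow-up description of cluster varieties in \cite{GHK}.

\begin{lemma}\label{div}
The automorphism $\sigma$ permutes $\T$ and permutes $\D$. The form $\omega$ is regular and nondegenerate along each member of $\D$. If $v(y^\mu)=0$ for all $v\in\D$, then $\mu=0$.
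\end{lemma}
\begin{proof}
The set $\T$ is determined by $\omega^m$, so it is preserved. The coordinates (\ref{chart}) have the same brackets as the $y^\mu$, which gives the second statement. The hypothesis of the third gives $\mu_k=\langle b_k,\mu\rangle=0$ for all $k$.

It remains to see that (\ref{mut}) does not change $\D$. We may assume $b_k=c_ka_0\neq0$. The two tori agree away from $1+y^{b_k}=0$. For $a=\pm a_0$ the members of $\D$ are the $v_{a_0,\zeta,j}$ with $-\ell(-a_0,1/\zeta)\le j\le\ell(a_0,\zeta)$. If $\zeta^{c_k}=-1$, passing to the new seed lowers $j$ and both bounds by $e_k$. Otherwise it changes none of them.

For any other $a$, put $a'=a+[\langle b_k,a\rangle]_+b_k$. Then $\ell'(a',\zeta)=\ell(a,\zeta)$. The toric divisor of $u_a$ is the toric divisor of $u_{a'}$ for the new seed, and $y'^{\,a'}=y^a$ on it. At the generic point of the hypersurface $y^a=\zeta$ in this divisor, $1+y^{b_k}$ is a monomial times a unit, so (\ref{mut}) is a local isomorphism there. For $j\ge1$ the valuation $v_{a,\zeta,j}$ is monomial with weights $(j,1)$ in local equations of the divisor and of the hypersurface inside it. It depends only on this pair, so $v_{a,\zeta,j}=v'_{a',\zeta,j}$.
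\end{proof}

\begin{lemma}\label{const}
If $g\in K^*$ and $\sigma g=\lambda g$ with $\lambda\in\C$, then $\lambda$ is a root of unity. No $g\in K$ satisfies $\sigma g=g+1$. Consequently $\sigma$ has finite order on every finite-dimensional $\sigma$-stable subspace of $K$.
\end{lemma}
\begin{proof}
Each injective linear map $p:M\to\mathbb R$ gives an expansion $g=\sum c_\mu y^\mu$ with $p(\mu)\to+\infty$. Only finitely many expansions occur, since each is determined by a vertex of the Newton polytope of the denominator. So $g$ has a finite set of leading coefficients and a finite set of constant terms.

Substituting (\ref{mut}) turns the expansions for the new seed into those for the old one. Every expansion of $y'^{\,\mu}$ has leading coefficient $1$. For $\mu\ne0$ it has no constant term: such a term requires $\mu\in\Q b_k$, and then $y'^{\,\mu}=y^\mu$. Hence the two finite sets are independent of the seed, and so they are the same for $g$ and $\sigma g$. This proves the first two claims.

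They also hold for powers of $\sigma$. On a finite-dimensional stable subspace some power of $\sigma$ is therefore unipotent. A nontrivial Jordan block would give a ratio $g$ sent to $g+1$.
\end{proof}

\subsection{Results from birational geometry}
Zero entropy is a birational invariant. It passes to inverses, to equivariant quotients, and to the generic fibre of a fibration with trivial action on the base; see \cite{DN}. We also use two deeper results.

\begin{theorem}[{\cite[main theorem]{BMS}}]\label{bms}
Let $f$ be a birational map of a complex variety $X$ with no nonconstant invariant rational function. If $f\times f$ has one on $X\times X$, then there is a dominant equivariant rational map from $X$ to a variety of positive dimension on which $f$ acts as an element of an algebraic group.
\end{theorem}

\begin{theorem}[Good minimal models]\label{gmm}
Let $X$ be a smooth complex projective variety. Let $\Delta$ be a simple normal crossing divisor with coefficients in $[0,1]\cap\Q$ such that $K_X+\Delta$ is pseudo-effective. Then there is a birational contraction of $(X,\Delta)$ to a log minimal model $(X',\Delta')$ on which $K_{X'}+\Delta'$ is semiample.
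\end{theorem}

For $\dim X\le3$ see \cite{KMM}. In general, a minimal model exists by \cite{O2}, it can be reached by a contraction by \cite[Theorem 4.1]{Bir}, and semiampleness is the main theorem of \cite{O1}. We use Theorem \ref{gmm} only in Proposition \ref{model}.

\section{Method of proof: translation quotients}
\begin{theorem}\label{square}
Let $f$ be a birational map of zero entropy of a complex variety $X$ of dimension $d\ge1$. Then $f\times f$ has a nonconstant invariant rational function.
\end{theorem}

\begin{corollary}\label{trans}
Suppose in addition that no iterate of $f$ has a nonconstant invariant function. Then, after replacing $f$ by an iterate, $X$ has a dominant equivariant rational map to $\mathbb G_a$, to $\mathbb G_m$ or to a nonzero abelian variety, on which $f$ acts by a translation of infinite order.
\end{corollary}
\begin{proof}
Apply Theorem \ref{bms}. For an iterate, the closure of the group generated by $f$ on the quotient is connected and commutative. It has no invariants, so it has a dense orbit, which is a commutative algebraic group. Such a group has a quotient of one of the three kinds.
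\end{proof}

The proof of Theorem \ref{square} uses the differentiation method of \cite{EKL}, the relation between small Seshadri constants and fibrations \cite{HK}, and a zero estimate in the manner of \cite{Phi}. It ends by comparing jets at general points of $X\times X$ with jets along graphs. As far as we recall, a comparison of this kind along the diagonal also occurs in \cite{O1}, and we claim no priority for that device.

Suppose that $(X,f)$ is a counterexample of least dimension. Taking symmetric functions shows that no iterate of $f$ or of $f\times f$ has a nonconstant invariant. By minimality, $f$ has no quotient of dimension strictly between $0$ and $d$.

We fix a large integer $n$ and put $n'=(2d+2)n$. In this section $c$ and $C$ denote positive constants that are \emph{independent of $n$}, and $k$ is a large and divisible integer chosen last. We freely replace $X$ by higher smooth projective models and pull divisors back to them. We write $H\le H'$ when $H'-H$ is pseudo-effective.

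\subsection{An almost invariant polarization}
Let $H_0$ be very ample on a fixed model. Choose a positive rational $\theta<1$ with $\theta^{-n'}\le3/2$, and put $P_0=\sum_{|j|\le j_0}\theta^{|j|}f^{j*}H_0$. By Siu's inequality \cite[Theorem 2.2.15]{Laz} and zero entropy, $f^{j*}H_0\le e^{o(|j|)}H_0$. So for large $j_0$ we have $f^{i*}P_0\le\frac32P_0+\frac12H_0\le2P_0$ whenever $|i|\le n'$.

Choose a rational $t>0$ with $P_0+2tK_X$ pseudo-effective. If $K_X$ is not pseudo-effective, we require that $P_0+3tK_X$ is not pseudo-effective. Otherwise we require $t\ge P_0\cdot H_0^{d-1}$. These conditions are unaffected by passing to higher models.

The divisor $Q=P_0+tK_X$ is big, and $P_0/t$ is $\Q$-linearly equivalent to a klt boundary. By \cite{BCHM}, on a high model $Q=P+E$, where $P$ is the pullback of an ample $\Q$-divisor on the log canonical model $X_c$ and $E\geq0$ is exceptional over $X_c$. As $E$ is the negative part of $Q$, every nef $H\le Q$ satisfies $H\le P$. Since $f^{i*}P\le2P_0+tK_X\le3Q$ and $E\cdot P^{d-1}=0$, we obtain
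\begin{equation}\label{pol}
f^{i*}P\le3P\quad(|i|\le n'),\qquad t\,K_X\cdot P^{d-1}\le P^d.
\end{equation}
The second inequality holds on every higher model too. Put $R=(P^d)^{1/d}$.

Let $k_0\subset\C$ be a countable algebraically closed field of definition for all our models and divisors. Call a point \emph{generic} if it lies on no proper subvariety defined over $k_0$. Generic points are conjugate over $k_0$, so $P$ has the same Seshadri constant $\varepsilon$ at all of them. We use two facts, for $X$ and for $X\times X$.

\smallskip\noindent
(D) Derivations of $\C/k_0$ act on the sections of a line bundle defined over $k_0$. At a generic point $w$, a section has multiplicity greater than $a$ if and only if all its derivatives of order at most $a$, in this sense, vanish at $w$. Indeed, if $z_i$ are local coordinates over $k_0$, the numbers $z_i(w)$ are algebraically independent. The derivations dual to them act on the leading form at $w$ as $-\partial/\partial z_i$.

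\smallskip\noindent
(S) If a set of $k_0$-derivations or $k_0$-automorphisms of $k_0(X)$ has no constants outside $k_0$, then it preserves no proper subvariety through a generic point. Indeed, such a subvariety gives a nontrivial stable ideal of $k_0(X)\otimes_{k_0}\C$. Take a shortest nonzero element $\sum g_i\otimes\lambda_i$ of the ideal, with $g_1=1$. All the $g_i$ are then constants, so the element is a unit.

\begin{lemma}\label{round}
We have $R\le C\varepsilon$.
\end{lemma}
\begin{proof}
An \emph{$s$-curve} at a generic point $w$ is an irreducible curve $\gamma\ni w$ with $P\cdot\gamma\le s\mult_w\gamma$. The tangent cones of the $s$-curves span a distribution $\mathcal E_s$ defined over $k_0$. Let $k_s\subset k_0(X)$ be its field of first integrals. It is algebraically closed in $k_0(X)$, it decreases with $s$, and for $s>\varepsilon$ it has transcendence degree less than $d$.

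By (\ref{pol}), $f$ sends $s$-curves to $3s$-curves, so $f^*k_{3s}\subset k_s$. For some $s=2\cdot3^i\varepsilon$ with $0\le i<d$ we have $k_s=k_{3s}$. This field is stable under $f$, so it equals $k_0$ by minimality.

Put $a=\lceil ks\rceil$. Suppose that a nonzero section $u$ of $kP$ has multiplicity greater than $da$ at a generic point $x$. Let $Z_i$ be the closure of the set of generic points where its multiplicity exceeds $ia$. For some $i<d$ the sets $Z_i$ and $Z_{i+1}$ have a common component $V$ through $x$.

At a generic point $w\in V$, the derivatives of $u$ of order at most $ia$ have multiplicity greater than $ks$. They therefore vanish on every $s$-curve at $w$, and by (D) these curves lie in $Z_i$. For very general $w\in V$ they lie in $V$. So $\mathcal E_s$ preserves $V$, contradicting (S). Hence $h^0(kP)\le\binom{da+d}{d}$, which gives $R\le ds$.
\end{proof}

\begin{lemma}\label{count}
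For $j\le kR$ we have $h^0(X,\mathcal O(8kP)\otimes S^j\Omega_X)\le C(kR)^d\operatorname{rank}S^j\Omega_X$. Moreover $K_X\cdot P^{d-1}\le CR^{d-1}$ on every high model.
\end{lemma}
\begin{proof}
The bundle $kP$ separates $b$-jets at very general points, with $b/k\to\varepsilon$ \cite[Theorem 5.1.17]{Laz}. Let $\mathcal F$ be a foliation of rank $\rho\ge1$. Off a set of codimension two, the $b$-jets of $kP$ along the leaves form a vector bundle, which is generically generated by global sections. Its determinant is a positive multiple of $kP+bK_{\mathcal F}/(\rho+1)$. Thus
\begin{equation}\label{fol}
P+\frac{\varepsilon}{\rho+1}K_{\mathcal F}\quad\text{is pseudo-effective.}
\end{equation}
If $K_X$ is not pseudo-effective, neither is $P+2tK_X\le P_0+3tK_X$, and (\ref{fol}) for $\mathcal F=T_X$ gives $\varepsilon<2(d+1)t$. Otherwise $\varepsilon\le P\cdot H_0^{d-1}\le Q\cdot H_0^{d-1}\le Ct$. So $R\le Ct$ in both cases, and (\ref{pol}) gives the second claim.

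Measure slopes against $P^{d-1}$. If the maximal destabilizing subsheaf of $T_{X_c}$ has positive slope, it is a foliation \cite{Miy}. By (\ref{fol}) its slope is then at most $CR^{d-1}$. Together with the bound on $K_X\cdot P^{d-1}$, this bounds all Harder--Narasimhan slopes of the cotangent sheaf above by $CR^{d-1}$.

Let $\gamma$ be the intersection of $d-1$ general members of $|k_1P|$, with $k_1$ large and independent of $k$. The map $X\to X_c$ is an isomorphism near $\gamma$. By the Mehta--Ramanathan--Flenner restriction theorem, the bundle $\mathcal E=\mathcal O(8kP)\otimes S^j\Omega_X$ satisfies $\mu_{\max}(\mathcal E|_\gamma)\le Ck_1^{d-1}kR^d$. Filtering sections by their orders of vanishing along the successive intersections gives
\[
h^0(X,\mathcal E)\le\sum_{i\in\mathbb N^{d-1}}h^0\big(\gamma,\mathcal E(-|i|k_1P)\big).
\]
The terms with $|i|>Ck/k_1$ vanish. Each of the others is at most $Ck_1^{d-1}kR^d\operatorname{rank}\mathcal E$. The first claim follows.
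\end{proof}

\subsection{Jets along an orbit}
Let $(Y,g,H)$ be either $(X,f,P)$ or $(X\times X,f\times f,\mathrm{pr}_1^*P+\mathrm{pr}_2^*P)$, and let $e=\dim Y$. Then $cR^e\le H^e\le CR^e$, and the Seshadri constant of $H$ at generic points is at least $cR$. For $|j|\le n'$ the class $4H-g^{j*}H$ is big. Multiplying by a section defined over $k_0$ embeds $g^{j*}H^0(kH)$ in $H^0(4kH)$, without changing multiplicities at generic points.

\begin{lemma}\label{multi}
If $n$ is large and $z$ is generic, the multipoint Seshadri constant of $H$ at $z,gz,\dots,g^{n-1}z$ is at least $cRn^{-1/e}$.
\end{lemma}
\begin{proof}
Let $a=\lfloor ckRn^{-1/e}\rfloor$ with $c$ small. By counting conditions, some nonzero section $u$ of $kH$ has multiplicity greater than $(e+1)a$ at $g^jz$ for all $|j|\le(e+1)n$.

For $0\le i\le e$, let $\Lambda_i\subset H^0(4kH)$ be spanned by the pullbacks under $g^j$, $|j|\le in$, of the derivatives of $u$ of order at most $ia$. Let $Z_i$ be the closure of the set of its generic base points. By (D), if $w\in Z_{i+1}$ is generic and $|j|\le n$, then $\Lambda_i$ has multiplicity greater than $a$ at $g^jw$. Let $d_i$ be the largest dimension of $Z_i$ at a point $g^jz$ with $|j|\le(e+1-i)n$. Then $e>d_0\ge\dots\ge d_e\ge0$.

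Suppose that $d_e>0$. Then $d_i=d_{i+1}=e-q$ for some $i$ and some $q<e$. Let $V$ be a component of $Z_{i+1}$ that realizes $d_{i+1}$. The varieties $g^jV$, for $0\le j<n$, are components of the base locus of $\Lambda_i$, and $\Lambda_i$ has multiplicity at least $a$ along each. They are distinct by (S). Each has $H$-degree at least $(cR)^{e-q}$, by \cite[Proposition 5.1.9]{Laz}.

Intersect $q$ general members of $\Lambda_i$ in turn, discarding before each step the components contained in the base locus. No discarded component contains any $g^jV$, and $H$ is nef. This gives
\[
n\,a^q(cR)^{e-q}\le(4k)^qH^e .
\]
So $n^{1-q/e}\le C$, which is false for large $n$.

Thus $d_e=0$. The points $g^jz$, $0\le j<n$, are isolated base points of $\Lambda_e$ of multiplicity at least $a$. Hence $4kH\cdot\gamma\ge a\sum_j\mult_{g^jz}\gamma$ for every irreducible curve $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{square}]
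Take $Y=X\times X$ and $a=\lfloor ckRn^{-1/(2d)}\rfloor$. By Lemma \ref{multi}, $H^0(kH)$ surjects onto $\bigoplus_{0\le j<n}\mathcal O_Y/\mathfrak m_{g^jz}^a$. This space has dimension $h\ge c(kR)^{2d}$. Choose a subspace $\Sigma\subset H^0(kH)$, defined over $k_0$, that maps isomorphically onto it.

Let $X'$ be a model on which the maps $f^j:X'\to X$, $0\le j<n$, are morphisms. Let $J^{a-1}$ denote the bundle of $(a-1)$-jets. The determinant $W$ of $\Sigma\otimes\mathcal O\to\bigoplus_jg^{j*}J^{a-1}(kH)$ is a nonzero section on $X'\times X'$, defined over $k_0$, of class
\[
\frac hn\sum_{0\le j<n}g^{j*}\Big(kH+\frac{a-1}{2d+1}K_Y\Big).
\]

For $0\le i<n$ let $\Gamma_i$ be the graph of $f^i$. Pulling back by $1\times f^i$ embeds $H^0(kH)$ in $H^0(4kH)$ as above, and carries $\Gamma_i$ to the diagonal. The conormal bundle of the diagonal is $\Omega_X$. So by Lemma \ref{count}, vanishing to order $b\le kR$ along $\Gamma_i$ imposes at most $Cb^d(kR)^d$ conditions. This number is at most $h/2$ for $b=\lfloor c_1kR\rfloor$, where $c_1>0$ is independent of $n$. For large $n$ we have $a\le b/2$.

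Choose a basis of $\Sigma$ in which half of the sections vanish to order $b$ along $\Gamma_i$. Since $g$ preserves $\Gamma_i$, the corresponding columns of the determinant vanish to order at least $b/2$ along $\Gamma_i$. A change of basis only rescales $W$, so $W$ vanishes to order at least $hb/4$ along every $\Gamma_i$.

Restrict $W$ to $\{x\}\times X'$ with $x$ generic. We get an effective divisor $\Theta$ with multiplicity at least $chkR$ at each of the $n$ points $f^ix$. By (\ref{pol}) and Lemma \ref{count}, $\Theta\cdot P^{d-1}\le ChkR^d$. Blow up the $n$ points, with exceptional divisors $E_i$. By Lemma \ref{multi} for $X$, the class $P-cRn^{-1/d}\sum E_i$ is nef. Intersecting its $(d-1)$st power with the strict transform of $\Theta$ gives
\[
n\cdot chkR\cdot(cRn^{-1/d})^{d-1}\le ChkR^d .
\]
Thus $n^{1/d}\le C$, a contradiction.
\end{proof}

\section{The generic level set}
We return to a reduced cluster map. Nothing in this section requires zero entropy.

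Let $\I\subset K$ be the field of $\sigma$-periodic functions. It is closed under the bracket and algebraically closed in $K$. It is algebraic over the field of first integrals, so replacing $\sigma$ by a power does not affect integrability. We do this so that $\sigma$ fixes $\I$ pointwise.

Let $\Ib$ be an algebraic closure of $\I$; as a field it is isomorphic to $\C$. Then $L=\Ib\otimes_\I K$ is the function field of a variety $F$ over $\Ib$, the generic level set. The bracket and $\sigma$ extend to $L$, and every power of $\sigma$ has fixed field $\Ib$. Write $\omega_F$ for the restriction of $\omega$ to $F$. For a transcendence basis $f_i$ of $\I$, the quotient $\Omega=\omega^m/\bigwedge df_i$ is a $\sigma$-invariant top-degree form on $F$. It has at most simple poles on every model.

\subsection{A regular model}
Call a divisorial valuation of $K$ \emph{horizontal} if it is trivial on $\I$. The extensions of such valuations to $L$ are unramified, and they are the divisors on models of $F$. Call a horizontal valuation, and its extensions, \emph{admissible} if it lies in $\T$, or if it lies in $\D$ and has an infinite $\sigma$-orbit.

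\begin{proposition}\label{model}
There is a normal projective model of $F$ on which every prime divisor is admissible.
\end{proposition}
\begin{proof}
We first show that the set $\D_0$ of periodic horizontal members of $\D$ is finite; compare \cite{Can}. Since $\C[M]$ is factorial, the divisors supported on $\D$ modulo principal ones form a finitely generated group. If $\D_0$ were infinite, a nonzero combination of its orbit sums would be the divisor on $\D$ of some $g\in K$. By Lemmas \ref{div} and \ref{const}, $\sigma g/g$ would be a root of unity. Then $g\in\I$, and horizontal valuations vanish on $g$, a contradiction.

Take a smooth projective model $Y$ of $K$ on which every member of $\D$ appears, with a morphism $\pi$ to a projective model of $\I$. Let $D$ be the sum of the divisors of $Y$ that lie in $\T$. Let $Z$ be the sum of those that lie in $\D_0$ or outside $\T\cup\D$. We may assume that $D+Z$ has simple normal crossings. The divisor of $\omega^m$ is $Z_0-D$, where $Z_0\ge0$ is supported on $Z$. Each $v\in\T$ has log discrepancy zero for $(Y,D-Z_0)$, while $(Y,D+Z)$ is log canonical. Hence $v(Z)=0$ for $v\in\T$.

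On the geometric generic fibre of $\pi$ we have $K_F+D+\frac12Z\sim_\Q Z_0+\frac12Z$. We claim that this divisor has Iitaka dimension zero. Let $g\in K$ have all its horizontal poles on $Z$. Its other poles are bounded by $\pi^*H$ for some effective very ample divisor $H$ on the base. Let $h_i\in\I$ be a basis of $H^0(\mathcal O(H))$. For some integer $l$ we then have
\[
v(g)\ge-l\quad(v\in\D_0),\qquad v(g)\ge\min_iv(h_i)\quad(v\in(\T\cup\D)\setminus\D_0).
\]
These conditions define a $\sigma$-stable subspace of $K$. It is finite-dimensional, since they bound the poles on a toric compactification. By Lemma \ref{const}, $g\in\I$. This proves the claim.

On a good minimal model of $(F,D+\frac12Z)$, the image of $Z_0+\frac12Z$ is effective, semiample and of Iitaka dimension zero. It is therefore zero. So all of $Z$ has been contracted, and only admissible divisors remain.
\end{proof}

From now on $F$ is this model, and $D$ is the sum of its divisors that come from $\T$. Then $\Omega$ has divisor $-D$. Let $A=\operatorname{Aut}^0(F,D)$. A subgroup $\mathbb G_a\subset A$ would fix $\Omega$. In a birational splitting $\mathbb A^1\times F_1$ we would have $\Omega=ds\wedge\Omega_1$, with a double pole at $s=\infty$. So $A$ contains no $\mathbb G_a$, and it is a semi-abelian variety.

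For a one-form $\alpha$ define the vector field $X_\alpha$ by $\iota_{X_\alpha}\omega=\alpha$. Let $t\in L^*$ have its divisor supported on $D$, and let $\beta\in\Omega_{\Ib/\C}$. The bracket is regular along $\D$ and logarithmic along $\T$, and $F$ is normal and projective. Hence
\begin{equation}\label{reg}
\{\log t,\Ib\}\subset\Ib,\qquad\text{and}\qquad X_{\dl t-\beta}\in\Lie A\ \text{ whenever it annihilates }\Ib .
\end{equation}
In particular $\Lie A$ contains
\[
\g=\{X_\beta:\ \beta\in\Omega_{\Ib/\C},\ X_\beta\Ib=0\}.
\]
The elements of $\g$ commute with $\sigma$. The brackets $\{f_i,f_j\}$ lie in $\I$, so $L\otimes\g$ is the kernel of $\omega_F$. Put $c=\dim\g$ and let $2r$ be the rank of $\omega_F$. Then $\dim F=c+2r$.

\subsection{Symplectic reduction of the level set}
Assume in this subsection that $r\ge1$, and put $\eta=\omega_F^r$. Let $\tilde F$ be an $A$-equivariant log resolution of $(F,D)$. Let $\tilde D$ be the union of the exceptional divisors and the transform of $D$. The forms $\omega_F$ and $\Omega$, and the vector fields in $\Lie A$, are logarithmic along $\tilde D$. The iterated residue of $\eta$ along a stratum of $\tilde D$ of codimension $2r$ is a constant. If it is nonzero, we call the stratum \emph{essential}.

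Let $\mathcal N$ be the set of valuations of $L/\Ib$ that are monomial, with rationally independent weights, along a stratum of codimension $2r$ on some normal crossing model where $\eta$ has nonzero residue. This set is $\sigma$-stable.

\begin{lemma}\label{strata}
The set $\mathcal N$ is nonempty. The centre on $\tilde F$ of each of its members lies in an essential stratum.
\end{lemma}
\begin{proof}
Take a model on which the divisors of the $y_i$ have simple normal crossings. On their complement, $\eta/(2\pi i)^{2r}$ defines a rational class in $\mathsf F^{2r}H^{2r}$, where $\mathsf F$ is the Hodge filtration. By \cite{Del} this class is nonzero, and $\mathsf F^{2r}\cap\overline{\mathsf F^{2r}}\cap W_{4r-1}=0$. So the class has nonzero image in weight $4r$. This means that some $2r$-fold residue is nonzero.

Near the centre on $\tilde F$ of $\nu\in\mathcal N$, write $\eta$ as a combination, with regular coefficients, of wedge products of forms $\dl z$. Here each $z$ is a unit or a local equation of a component of $\tilde D$. A product that involves a unit has no residue at $\nu$. So some product of the other kind has a coefficient that does not vanish at the centre, and its stratum is essential.
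\end{proof}

\begin{proposition}\label{group}
\begin{enumerate}
\item[(a)] The space $\g$ is the Lie algebra of a connected algebraic subgroup $G\subset A$, and $G$ has a dense orbit on each essential stratum.
\item[(b)] Let $t\in L^*$ be $G$-invariant, with divisor supported on $D$. Then for some $a\in\Ib^{\,*}$ the field $X_{\dl(t/a)}$ is a rational multiple of the generator of a homomorphism $\mathbb G_m\to A$. In particular $t/a$ Poisson commutes with $\Ib$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $S$ be an essential stratum, cut out by local equations $z_1,\dots,z_{2r}$ of $\tilde D$, and let $\kappa=\Ib(S)$. Fix a monomial valuation along $S$ with independent weights. Each $g\in L^*$ has an initial form $g_0z^\mu$ with $g_0\in\kappa^*$. Logarithmic forms over $\C$ can be reduced at this valuation, and $\dl g$ reduces to $\dl g_0+\sum\mu_i\dl z_i$.

In the reduction $\bar\omega$ of $\omega$, the coefficients $c_{ij}$ of $\dl z_i\wedge\dl z_j$ are rational. They form an invertible matrix because $S$ is essential. Completing the square gives
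\begin{equation}\label{sq}
\bar\omega=\sum_{i<j}c_{ij}\,\theta_i\wedge\theta_j+\omega_1,\qquad\theta_i=\tfrac1e\dl w_i,\quad w_i\in\kappa^*z_i^e,\quad\omega_1\in\Omega^2_{\kappa/\C},
\end{equation}
for some integer $e>0$. Since $\omega_F^{r+1}=0$, the form $\omega_1$ restricts to zero on $S$. So the kernel of the reduction of $\omega_F$ is $\{\theta_1=\dots=\theta_{2r}=0\}$, and it projects isomorphically onto the tangent space of $S$.

(a) Let $\xi_1,\dots,\xi_c$ be a basis of $\g$. The forms $\iota_{\xi_1}\cdots\iota_{\xi_c}\Omega$ and $\eta$ have the same kernel, so they are proportional. Their ratio is $\sigma$-invariant, so it lies in $\Ib^{\,*}$. As $\eta$ has nonzero reduction, the reductions of the $\xi_i$ are independent. They therefore form a basis of $\{\theta_i=0\}$, and restrict to a frame at the generic point of $S$.

Let $\zeta\in\Lie A$. Since $A$ is commutative, the coefficients of $\zeta|_S$ in this frame are constant. Hence $\Lie A=\g\oplus\Lie A_S$, where $A_S$ is the identity component of the subgroup that fixes $S$ pointwise. A group acting faithfully with a fixed point is linear, so $A_S$ is a torus. It acts faithfully on the normal bundle of $S$, and $\zeta\in\Lie A_S$ acts there with weights $\theta_i(\zeta)$.

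The $w_i$ are rational functions on this normal bundle. Let $G$ be the identity component of their common stabilizer in $A$. Its Lie algebra contains $\g$ and meets $\Lie A_S$ in zero, so it equals $\g$.

(b) By (\ref{reg}), $X_{\dl t}$ defines a linear form on $\Omega_{\Ib/\C}$. This form vanishes on the radical of the Poisson pairing, because $\g t=0$. So for some $\beta$ the field $\zeta=X_{\dl t-\beta}$ annihilates $\Ib$, and it lies in $\Lie A$. Changing $\beta$, we may assume that $\zeta\in\Lie A_S$.

Now reduce the identity $\iota_\zeta\omega=\dl t-\beta$ using (\ref{sq}). We get
\[
\sum_{i,j}c_{ij}\theta_i(\zeta)\,\theta_j=\sum_j\mu_j\theta_j+\tfrac1e\dl a_1-\beta,\qquad\mu_j\in\Z,\quad a_1\in\kappa^* .
\]
So the weights $\theta_i(\zeta)$ are rational, and $\beta=\frac1e\dl a_1$. The last equation shows that $a_1$ is constant on $S$. Take $a=a_1^{1/e}\in\Ib$.
\end{proof}

\section{Integrability for cluster maps}
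\subsection{Zero entropy implies integrability}
Assume that $\hat\varphi$ has zero entropy. We must show that $r=0$. Suppose that $r\ge1$. The field $L^G$ is the field of constants of $\g$. It is $\sigma$-stable and has transcendence degree $2r$ over $\Ib$. On it $\sigma$ has zero entropy and no nonconstant periodic function. After passing to an iterate, Corollary \ref{trans} gives a $G$-invariant quotient of $F$ on which $\sigma$ is a translation of infinite order. We exclude the three possibilities.

\medskip\noindent\textbf{An abelian variety.}
The quotient map is a morphism on $\tilde F$. By Proposition \ref{group}(a) it sends each essential stratum to a point. By Lemma \ref{strata}, the centres of the valuations in $\mathcal N$ then form a nonempty finite set of points of the abelian variety. This set is stable under a translation of infinite order, which is impossible.

\medskip\noindent\textbf{The additive group.}
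After rescaling, some $g\in L$ satisfies $\sigma g=g+1$. Its normalized trace to $K$ satisfies the same equation. This contradicts Lemma \ref{const}.

\medskip\noindent\textbf{The multiplicative group.}
There is a nonzero $t\in L^G$ with $\sigma t=qt$, where $q\in\Ib^{\,*}$ is not a root of unity. We will show that $q\in\C$.

Any solution of such an equation has its divisor supported on $D$. Otherwise it would have zeros or poles over an infinite orbit in $\D$. By Proposition \ref{group}(b) we may rescale $t$ so that it commutes with $\Ib$. Then $q=\sigma t/t$ commutes with $\Ib$ as well. Choose a finite Galois extension $\I'/\I$ such that $t\in K'=\I'K$. Its Galois group commutes with $\sigma$ and preserves the bracket.

\begin{lemma}\label{unram}
Let $v'$ be a valuation of $K'$ that extends some $v\in\D$. Then $v'(q)=0$, and the inertia group of $v'$ fixes $q$.
\end{lemma}
\begin{proof}
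Both claims are clear if $v$ is horizontal. Otherwise some nonzero element of $\I$ vanishes along the whole $\sigma$-orbit of $v$, so this orbit is finite. Hence a power $\sigma^l$ fixes $v'$, and $\sigma^lt=q^lt$ gives $v'(q)=0$. The same holds for all conjugates of $q$.

Suppose that an inertia element $w$ moves $q$. Then $wq-q$ has positive valuation at $v'$, and its conjugates have nonnegative valuation. Its norm $f_0\in\I$ is therefore nonzero, with $v(f_0)>0$. It commutes with $\Ib$, so $X_{df_0}\in\g$, and $f_0$ commutes with all of $L^G$.

Put $t'=wt/t$. It commutes with $\Ib$, so it lies in $L^G$. It satisfies $\sigma t'=(wq/q)t'$, so its divisor is supported on $D$ and $t'\notin\Ib$. Let $a'$ be given by Proposition \ref{group}(b) for $t'$. Then $a'$ commutes with $\Ib$, so $X_{\dl a'}\in\g$. Since $t'\notin\Ib$, the field $X_{\dl t'}$ does not lie in $L\otimes\g$. The corresponding $\mathbb G_m$ therefore acts nontrivially on $L^G$. An eigenfunction $u\in L^G$ of nonzero weight satisfies
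\begin{equation}\label{br}
\{\log t',\log u\}\in\Q^* .
\end{equation}

We now compute this bracket at $v$. Complete $z=f_0^{1/v(f_0)}$ to \'etale local coordinates $z,s_1,\dots,s_{2m-1}$ at the generic point of $v$. Extend $v'$ to $L$, and expand $t'$ and $u$ as Puiseux series in $z$. Both functions commute with $z$. So we may subtract multiples of $dz$ from $\dl t'$ and $\dl u$ without changing their pairing, which gives
\[
\{\log t',\log u\}=\sum_{i,j}\frac{\partial\log t'}{\partial s_i}\,\frac{\partial\log u}{\partial s_j}\,\{s_i,s_j\}.
\]
Since $w$ lies in the inertia group, $t'$ is a root of unity plus terms of positive order. So the first factor in each summand has positive order. The second factor has nonnegative order, and so does the third by Lemma \ref{div}. The sum thus has positive order, contradicting (\ref{br}).
\end{proof}

By Lemma \ref{unram} and purity of the branch locus, the normalization of $T$ in $K(q)$ is finite \'etale over $T$. It is therefore a torus, and $q$ is a unit on it. So a power of $q$ is a constant multiple of a monomial $y^\mu$. By Lemmas \ref{unram} and \ref{div} we have $\mu=0$, and so $q\in\C$.

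The norm $t_0\in K$ of $t$ now satisfies $\sigma t_0=q^{[K':K]}t_0$. By Lemma \ref{const}, $q$ is a root of unity. This is a contradiction.

\medskip
We conclude that $r=0$. So $F$ is isotropic, which proves (i)$\Rightarrow$(ii). Moreover $\g$ spans the tangent space of $F$, so the commutative group $A$ acts faithfully with a dense orbit. Thus $F$ is birational to $A$. The map $\sigma$ commutes with $\g=\Lie A$, so it is a translation. This proves the last sentence of Theorem \ref{main}.

\subsection{Integrability implies at most quadratic growth}
Bellon \cite{Bel} gave arguments in this direction. The proof below does not use Proposition \ref{model}.

Assume (ii), so that $\omega_F=0$. For a derivation $\partial$ of $\Ib/\C$, choose a lift to $L$ and put $\alpha_\partial=(\iota_\partial\omega)|_F$. This form is independent of the lift, so it is $\sigma$-invariant. It has logarithmic poles on every model, because the lift can be chosen logarithmic along any given horizontal divisor. The forms $\alpha_\partial$ span the cotangent space of $F$, because $\omega$ is nondegenerate.

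The $\alpha_\partial$ are thus pulled back from invariant forms on the quasi-Albanese variety \cite{Iit} of a smooth open subset of $F$. Let $A'$ be the quotient of that variety by the largest connected subgroup on which they all vanish. Shrinking the open set does not change $A'$. So $\sigma$ induces an affine automorphism of $A'$, whose linear part $\psi$ fixes each $\alpha_\partial$. The forms vanish on the image of $\psi-1$, and hence $\psi=1$. Therefore $\sigma$ acts on $A'$ as translation by some $s$. The map $F\dashrightarrow A'$ is generically finite onto its image.

We use Weil heights over the function field $K/\C$. Then $\deg\hat\varphi^n$ is the height of the point $p_n=(\sigma^ny_1,\dots,\sigma^ny_{2m})$. Each $p_n$ is a point of $F$ over $\overline K$ that is generic over $\Ib$, and its image in $A'$ has the form $s_0+ns$. On a semi-abelian variety the height of $s_0+ns$ is $O(n^2)$; the proof in \cite{Ser} uses only the formal properties of heights. Each $y_i$ satisfies a fixed algebraic equation whose coefficients are rational functions on $A'$. So the height of $p_n$ is $O(n^2)$ too. This proves (ii)$\Rightarrow$(iii). As (iii)$\Rightarrow$(i) is immediate, Theorem \ref{main} is proved.

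\begin{proof}[Proof of Theorem \ref{uncond}]
The first assertion has just been shown. Suppose that $\hat\varphi$ has zero entropy and $\I=\C$. Then Corollary \ref{trans} applies to $T$ itself. A rational variety has no dominant map to a nonzero abelian variety, and Lemma \ref{const} excludes the other two quotients. So $\I\ne\C$. If $2m\le4$, it follows that $\dim F\le3$, and Proposition \ref{model} needs only the classical case of Theorem \ref{gmm}.
\end{proof}

\subsection{Integrability for bipartite recurrent quivers}
A bipartite recurrent quiver is encoded by two commuting adjacency matrices $\Gamma$ and $\Delta$ on its vertex set. Its $T$-system is
\[
T_v(t+1)T_v(t-1)=\prod_uT_u(t)^{\Gamma_{uv}}+\prod_uT_u(t)^{\Delta_{uv}},
\]
and the shift $t\mapsto t+2$ is a cluster map. Suppose that the quiver is connected and has a weakly subadditive labeling. By \cite{GP2}, the components of each of $\Gamma$ and $\Delta$ are then either all affine $ADE$ diagrams, or all finite $ADE$ diagrams with one Coxeter number.

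\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{main} it suffices to bound the degrees by a polynomial. If both graphs are of finite type, the system is periodic \cite{GP1}. So we may assume that $\Gamma$ is affine.

The monomials $Y_v(t)=\prod_uT_u(t)^{\Delta_{uv}-\Gamma_{uv}}$ of one cluster generate a subgroup of finite index in its reduced monomials. They satisfy
\[
Y_v(t+1)Y_v(t-1)=\prod_u(1+Y_u(t))^{\Delta_{uv}}(1+Y_u(t)^{-1})^{-\Gamma_{uv}} .
\]
It is enough to bound the degrees in this system with independent initial values, $Y_v(0)=\mathsf y_v$ or $Y_v(-1)=\mathsf y_v^{-1}$ according to the colour of $v$. Fix a vertex $w$. Let $\mathbf c(t)$ be the vector of orders of the $Y_v(t)$ at $\mathsf y_w=0$, and let $\mathbf d(t)$ be the vector of their degrees in $\mathsf y_w$. Then
\[
\mathbf c(t+1)+\mathbf c(t-1)=\Gamma[\mathbf c(t)]_+-\Delta[-\mathbf c(t)]_+ ,
\]
and $\mathbf d$ satisfies the same recurrence with $\Gamma$ and $\Delta$ exchanged. After a shift of time, both vectors equal $0$ at $t=-1$ and $e_w$ at $t=0$.

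Define Chebyshev polynomials by $U_{-1}=0$, $U_0=1$ and $U_{t+1}(x)=xU_t(x)-U_{t-1}(x)$. By the McKay correspondence, $U_t(\Gamma)$ has nonnegative entries for all $t\ge0$. So $\mathbf c(t)=U_t(\Gamma)e_w$. If $\Delta$ is affine, then likewise $\mathbf d(t)=U_t(\Delta)e_w$. If $\Delta$ has Coxeter number $h$, then $U_t(\Delta)\ge0$ for $0\le t\le h-2$ and $U_{h-1}(\Delta)=0$. In that case $\mathbf d(h+j)=-U_j(\Gamma)U_{h-2}(\Delta)e_w$ for $j\ge0$. Both matrices have spectrum in $[-2,2]$, so $\mathbf c$ and $\mathbf d$ grow at most linearly.

By \cite[Propositions 3.13 and 5.1]{FZ}, $Y_v(t)$ is a monomial with exponents given by the vectors $\mathbf c(t)$, multiplied by $\prod_uF_u(t)^{\Delta_{uv}-\Gamma_{uv}}$. Here the $F_u(t)$ are polynomials, and their degrees $\mathbf f(t)$ in $\mathsf y_w$ satisfy
\[
\mathbf f(t+1)+\mathbf f(t-1)=\Gamma\mathbf f(t)+[\mathbf d(t)]_+\qquad(t\ge0).
\]
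So $\mathbf f$ grows at most polynomially, and hence so do the degrees of the $Y_v(t)$.
\end{proof}

The case $\Delta=0$ consists of the bipartite friezes of finite and affine type. It includes $\tilde D_N$ for every even $N$, the family left open in \cite{Pal}.

\begin{thebibliography}{99}\small
\bibitem{BMS} J. Bell, R. Moosa, M. Satriano, On invariant rational functions under rational transformations, arXiv:2306.11108.
\bibitem{Bel} M. Bellon, Algebraic entropy of birational maps with invariant curves, Lett. Math. Phys. 50 (1999).
\bibitem{BV} M. Bellon, C.-M. Viallet, Algebraic entropy, Comm. Math. Phys. 204 (1999).
\bibitem{Bir} C. Birkar, Existence of log canonical flips and a special LMMP, Publ. Math. IH\'ES 115 (2012).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem{Can} S. Cantat, Invariant hypersurfaces in holomorphic dynamics, Math. Res. Lett. 17 (2010).
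\bibitem{Del} P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971).
\bibitem{DF} J. Diller, C. Favre, Dynamics of bimeromorphic maps of surfaces, Amer. J. Math. 123 (2001).
\bibitem{DN} T.-C. Dinh, V.-A. Nguy\^en, Comparison of dynamical degrees for semi-conjugate meromorphic maps, Comment. Math. Helv. 86 (2011).
\bibitem{EKL} L. Ein, O. K\"uchle, R. Lazarsfeld, Local positivity of ample line bundles, J. Differential Geom. 42 (1995).
\bibitem{FZ} S. Fomin, A. Zelevinsky, Cluster algebras IV: coefficients, Compos. Math. 143 (2007).
\bibitem{FH} A. Fordy, A. Hone, Discrete integrable systems and Poisson algebras from cluster maps, Comm. Math. Phys. 325 (2014).
\bibitem{GP1} P. Galashin, P. Pylyavskyy, The classification of Zamolodchikov periodic quivers, Amer. J. Math. 141 (2019).
\bibitem{GP2} P. Galashin, P. Pylyavskyy, Quivers with subadditive labelings: classification and integrability, arXiv:1606.04878.
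\bibitem{GP3} P. Galashin, P. Pylyavskyy, Quivers with additive labelings: classification and algebraic entropy, arXiv:1704.05024.
\bibitem{GSV} M. Gekhtman, M. Shapiro, A. Vainshtein, Cluster algebras and Weil--Petersson forms, Duke Math. J. 127 (2005).
\bibitem{Giz} M. Gizatullin, Rational $G$-surfaces, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).
\bibitem{GK} A. Goncharov, R. Kenyon, Dimers and cluster integrable systems, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).
\bibitem{GHK} M. Gross, P. Hacking, S. Keel, Birational geometry of cluster algebras, Algebr. Geom. 2 (2015).
\bibitem{HK} J.-M. Hwang, J. Keum, Seshadri-exceptional foliations, Math. Ann. 325 (2003).
\bibitem{Iit} S. Iitaka, Logarithmic forms of algebraic varieties, J. Fac. Sci. Univ. Tokyo 23 (1976).
\bibitem{IK} T. Ishibashi, S. Kano, Algebraic entropy of sign-stable mutation loops, arXiv:1911.07587.
\bibitem{KMM} S. Keel, K. Matsuki, J. McKernan, Log abundance theorem for threefolds, Duke Math. J. 75 (1994); corrections, 122 (2004).
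\bibitem{Laz} R. Lazarsfeld, Positivity in Algebraic Geometry I, Springer, 2004.
\bibitem{MF} A. Mishchenko, A. Fomenko, Generalized Liouville method of integration of Hamiltonian systems, Funct. Anal. Appl. 12 (1978).
\bibitem{Miy} Y. Miyaoka, Deformations of a morphism along a foliation and applications, Proc. Sympos. Pure Math. 46 (1987).
\bibitem{Nek} N. Nekhoroshev, Action-angle variables and their generalizations, Trans. Moscow Math. Soc. 26 (1972).
\bibitem{O1} OpenAI, Log abundance in characteristic zero, preprint, 24 September 2026, github.com/openai/math.
\bibitem{O2} OpenAI, Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs, preprint, 24 September 2026, github.com/openai/math.
\bibitem{Pal} J. Pallister, Linear relations and integrability for cluster algebras from affine quivers, arXiv:1909.10306.
\bibitem{Phi} P. Philippon, Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs, Bull. Soc. Math. France 114 (1986).
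\bibitem{Ser} J.-P. Serre, Quelques propri\'et\'es des groupes alg\'ebriques commutatifs, appendix in Ast\'erisque 69--70 (1979).
\end{thebibliography}
\end{document}
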